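# The Penrose Theorem for the Synthetic Null Energy Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** McCann's synthetic null energy condition $\mathsf{NEC}(N)$ asks a Lorentzian length space to have dimension at most $N$ and, on each compact set, some lower bound on its timelike Ricci curvature. We prove that it implies Penrose's singularity theorem on every globally hyperbolic space in which null geodesics inherit affine parameters from timelike ones. The light fronts leaving a trapped region either sweep out a compact set or contain an incomplete null ray of affine length at most $(N-2)/\kappa$, where $-\kappa$ bounds the initial expansion. This constant is optimal. No manifold structure, non-branching assumption or uniqueness of affine parameters is required. Hawking's area theorem follows as well. Both results come from a decomposition of the reference measure into null needles of density $(1-t)^{N-2}$, obtained by comparing null transport with a family of timelike $L^1$ transports.

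## 1. Introduction

The null energy condition requires the Ricci curvature of a spacetime to be non-negative on null vectors. It is the only curvature hypothesis in two basic results on black holes. Penrose [23] showed that a closed trapped surface, in a spacetime with a non-compact Cauchy surface, forces some null geodesic to be incomplete. Hawking [13] showed that area cannot decrease along a future complete horizon (see also [11]). Both proofs differentiate the metric twice, so an incomplete geodesic might only signal a loss of smoothness. This has motivated extensions of Penrose's theorem to $C^{1,1}$ metrics by Kunzinger–Steinbauer–Vickers [17] and to $C^1$ metrics by Graf [12].

Optimal transport makes it possible to drop the manifold altogether. Following McCann [20] and Mondino–Suhr [22], Cavalletti and Mondino [10] defined timelike curvature-dimension conditions on the Lorentzian length spaces of Kunzinger and Sämann [16], and proved Hawking's singularity theorem there (see also [2, 3]). McCann [21] then observed that a smooth spacetime satisfies the null energy condition exactly when its timelike Ricci curvature is bounded below on each compact set, and took this as the synthetic definition. Whether this definition implies Penrose's theorem was left open.

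The closest earlier work uses a different hypothesis. Ketterer [14] and Cavalletti–Manini–Mondino [6] characterized the smooth condition by transport inside null hypersurfaces. In [7] (see the survey [8]), the latter authors introduced synthetic null hypersurfaces, which carry a gauge and a measure as additional data, and imposed on them an entropy inequality $\mathsf{NC}^e(N)$. From it they derived an area theorem, and a Penrose theorem for continuous metrics. In that approach the focusing of null generators is the assumption.

In this work we deduce null focusing from the timelike theory, using only the time separation and the spacetime volume.

### 1.1 Removing two dimensions

Timelike curvature conditions make no statement about null transport, whose cost vanishes. One can approximate a null cone by timelike geodesics, and the curvature bound $K$ then disappears because it enters through $K\tau^2$. What remains is that contracting a set towards a point multiplies its volume by at least $(1-t)^N$.

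This falls short in two ways. First, the generators of a light front aim at different points, so many contractions must be combined, and they may overlap when geodesics branch. Second, cross-sections of a light front have dimension $N-2$. One direction across the fronts and one along the generators must therefore be split off.

### 1.2 Comparing timelike and null transport, and main result

Precise definitions are in Sections 2 and 4. Null geodesics are uniform limits of timelike geodesics parametrized on $[0,1]$ proportionally to proper time. For affine length to make sense, these parametrizations must not degenerate. We call $X$ *affinely regular* if timelike geodesics with end points in a compact set are equicontinuous. This holds, for instance, for locally Lipschitz metrics.

A *shell* $(W,u)$ is a family of achronal fronts $\{u=c\}$. Its *generators* are the null geodesics lying in a front. A *collar* $(U,\lambda)$ is a compact piece of the shell with a parameter $\lambda\in[0,a]$ that is affine, or merely concave, along generators. We write $A^s$ for the set reached from $A\subset U$ by following generators until $\lambda$ has grown by $s$. The collar is *$\kappa$-trapped*, for $\kappa>0$, if
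$$\mathfrak m(A^s)\le e^{-\kappa s}\,\mathfrak m(A)\qquad\text{for all } s\in(0,a)\text{ and all compact }A\subset\{0<\lambda<a-s\}.\tag{1.1}$$
For a smooth metric and affine $\lambda$, this says that the null expansion is at most $-\kappa$.

**Main Theorem 1.1.** *Let $X$ be an affinely regular spacetime such that $(X,\mathfrak m)$ satisfies $\mathsf{NEC}(N)$, $N\in[2,\infty)$. Let $(W,u)$ be a shell with a collar $(U,\lambda)$.*

1. *(Penrose.) Suppose that $W$ issues from the collar and that the collar is $\kappa$-trapped. Then either $W$ is compact, or it contains an incomplete null ray starting on $\{\lambda=0\}$, of affine length at most $(N-2)/\kappa$.*
2. *(Hawking.) Suppose that $W$ contains no incomplete null ray. Let $s\in(0,a)$, and let $A\subset\{\lambda<a-s\}$ be a compact set, each point of which is joined by generators to arbitrarily distant points. Then $\mathfrak m(A^s)\ge\mathfrak m(A)$.*

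Non-compact Cauchy slices exclude the first alternative in (1), and for smooth metrics one recovers the classical theorem (Subsection 7.2).

### 1.3 Main ingredients of proof

The strategy comes from the globalization theorem of Cavalletti and Milman [9], which builds on [5]. They slice a quadratic transport by the level sets of a potential and treat each slice as an $L^1$ problem. The spacing between slices is then controlled by an inequality that involves no measure, and this separates one dimension of the Jacobian from the others. We carry out this plan for a transport of zero cost.

1. We order the end points of the generators by the value of $u$, and consider the time separation $T_i$ from the first $i$ of them. The *logarithmic spacings* $\log(T_i/T_{i-1})$ telescope, and so form a partition of unity up to normalization. This replaces non-branching.

2. Under contraction towards the $i$-th point, the $i$-th spacing grows by a factor of at least $(1-t)^{-1}$ (Proposition 3.1). This removes the direction across the fronts.

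3. The weighted volume is then nearly an excessive measure for a Markov chain running along geodesics. The Riesz decomposition of potential theory writes it as a sum over trajectories, which removes the direction along the generators.

The outcome is Theorem 5.1, a null counterpart of the needle decompositions of [19, 15, 10].

# Part I. Causal Theory

## 2. Preliminaries

### 2.1 Geodesics

We work with a Lorentzian pre-length space $(X,\mathsf d,\ll,\le,\tau)$ [16]. Thus $\tau(x,y)>0$ exactly when $x\ll y$, which implies $x\le y$, and
$$\tau(x,z)\ge\tau(x,y)+\tau(y,z)\qquad\text{for }x\le y\le z.\tag{2.1}$$
A *timelike geodesic* is a curve $\gamma\in C([0,1],X)$ with $\tau(\gamma_s,\gamma_t)=(t-s)\tau(\gamma_0,\gamma_1)>0$ for $s<t$. We call $X$ a *spacetime* if it is globally hyperbolic and geodesic in the following sense:

- $\mathsf d$ is proper, $\le$ is a closed partial order, and $\tau$ is finite and continuous;
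- $J(P):=J^+(P)\cap J^-(P)$ is compact for every compact $P$;
- the sets $I^\pm(x)$ are non-empty, and any $x\ll y$ are joined by a timelike geodesic.

Let $\mathrm{Geo}$ be the closure of the set of timelike geodesics in $C([0,1],X)$. Its elements are causal curves, and those with $\tau(\gamma_0,\gamma_1)=0$ are the *null geodesics*. Restrictions of elements of $\mathrm{Geo}$, affinely reparametrized on $[0,1]$, belong to $\mathrm{Geo}$.

**Definition 2.1.** $X$ is *affinely regular* if, for every compact $P$, the timelike geodesics with end points in $P$ are equicontinuous.

We assume this from now on. By Arzelà–Ascoli, the elements of $\mathrm{Geo}$ with end points in a compact set form a compact set. Any $x\le y$ are joined by an element of $\mathrm{Geo}$, as one sees by approximating $y$ from $I^+(y)$.

For $x\ll y$ and $t\in(0,1)$ put
$$M_t(x,y):=\{z:\ \tau(x,z)=t\,\tau(x,y),\ \tau(z,y)=(1-t)\tau(x,y)\},$$
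and define $M_t(A,y)$ and $M_t(A,B)$ by taking unions. By (2.1), a chronological chain along which $\tau$ is additive can be interpolated by a single timelike geodesic. In particular, $M_t(x,y)$ is the set of points $\gamma_t$ of timelike geodesics from $x$ to $y$.

A *null ray* is a curve $\sigma:[0,L)\to X$, contained in no compact set, such that $t\mapsto\sigma(t\ell)$ is a null geodesic for each $\ell<L$. It is *incomplete* if $L<\infty$.

### 2.2 Shells and collars

**Definition 2.2.** A *shell* is a closed, causally convex set $W$ with a continuous function $u:W\to\mathbb R$ such that
$$x\le y\Rightarrow u(x)\le u(y),\qquad x\ll y\Rightarrow u(x)<u(y).$$
A *generator* is an element of $\mathrm{Geo}$ in $W$ along which $u$ is constant.

Generators are null geodesics. Two points $x\le y$ of $W$ are joined by one exactly when $u(x)=u(y)$.

**Definition 2.3.** A *collar* is a compact set $U\subset W$ with a continuous function $\lambda:U\to[0,a]$ having the following property. If $\gamma$ is a generator with $\gamma_0\in U$ and $\gamma_1\notin U$, then $\gamma^{-1}(U)$ is an interval $[0,t_*]$, the function $\lambda\circ\gamma$ is concave on it, and $\lambda(\gamma_{t_*})=a$.

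The shell *issues from* the collar if $W$ is the closure of its interior and every point of $W$ is the end point of a generator starting on $S:=\{\lambda=0\}$.

For compact $A\subset U$ we define the compact set
$$A^s:=\{y\in U:\ \exists x\in A,\ x\le y,\ u(y)=u(x),\ \lambda(y)=\lambda(x)+s\}.$$
If $\gamma$ is as in Definition 2.3 and $\lambda(\gamma_0)<a$, its *affine length* is
$$\Lambda(\gamma):=(\lambda\circ\gamma)'(0+)\ \ge\ a-\lambda(\gamma_0).$$
Likewise, a ray $\sigma:[0,L)\to W$ on which $u$ is constant, starting in $\{\lambda<a\}$, has affine length $L\cdot(\lambda\circ\sigma)'(0+)$.

## 3. Time Separation from Sublevel Sets

Given a finite list $y_1,\dots,y_n\in X$, set
$$T_0:=0,\qquad T_i(x):=\max_{l\le i}\tau(x,y_l).$$

### 3.1 The spacing inequality

**Proposition 3.1.** *If $T_{i-1}(x)<T_i(x)$ and $z\in M_t(x,y_i)$, then*
$$T_i(z)=(1-t)T_i(x),\qquad \frac{T_{i-1}(z)}{T_i(z)}\le\left(\frac{T_{i-1}(x)}{T_i(x)}\right)^{\frac1{1-t}}.$$

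*Proof.* Put $r:=T_i(x)=\tau(x,y_i)$ and $q:=T_{i-1}(x)/r<1$. If $l<i$ and $z\ll y_l$, then (2.1) gives $\tau(z,y_l)\le\tau(x,y_l)-tr$. Hence
$$T_{i-1}(z)\le(q-t)^+r<(1-t)r=\tau(z,y_i),$$
which proves the first claim. The second follows from Bernoulli's inequality:
$$q^{1/(1-t)}\ge1+\frac{q-1}{1-t}=\frac{q-t}{1-t}.\qquad\square$$

### 3.2 Choice of targets

Let $(C,u)$ be a compact shell and let $Z\subset C$ be compact and non-empty. The set
$$E:=\{x\in C:\ x\text{ is the initial point of a generator ending in }Z\}\tag{3.1}$$
is compact. We need lists along which $T_i(x)$ climbs in small steps, and only through targets close to the front containing $x$.

**Proposition 3.2.** *There is a compact, causally convex set $P\supset C$ with the following property. For every $\eta>0$ there is $\varepsilon\in(0,\eta]$ such that, for every $\varepsilon'>0$, some list $y_1,\dots,y_n\in P$ satisfies, for all $x\in E$:*

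*(a) $T_n(x)\ge\varepsilon$;*

*(b) if $T_{i-1}(x)<\min(\varepsilon,T_i(x))$, then $T_i(x)-T_{i-1}(x)\le\varepsilon'$, and there is $z\in Z$ with $\mathsf d(y_i,z)\le\eta$ and $u(z)\le u(x)+\eta$.*

*Proof.* **Step 1.** By compactness there are $\theta>0$ and a finite set $F$ such that each $z\in Z$ satisfies $\tau(p,z)\ge\theta$ for some $p\in F$. Let $Q$ be the union of $F$ and the closed $1$-neighborhood of $C$, and put $P:=J(Q)$.

Let $\omega$ be the modulus of continuity of $u$. For $\delta\in(0,1)$ put
$$\zeta(\delta):=\sup\{\tau(x,y):\ x\in E,\ z\in Z,\ \mathsf d(y,z)\le\delta,\ u(z)\le u(x)+\omega(\delta)\}.$$
Since $u(z)\le u(x)$ forces $\tau(x,z)=0$, compactness gives $\zeta(\delta)\to0$ as $\delta\to0$. Fix $\delta\le\eta/2$ so small that $\omega(\delta)\le\eta$ and $\zeta:=\zeta(\delta)<\theta$. By affine regularity, we may also require that every timelike geodesic $\sigma$ with end points in $Q$ satisfy
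$$\mathsf d(\sigma(s),\sigma(1))\le\eta/2\qquad\text{whenever }1-s\le\zeta/\theta.\tag{3.2}$$

**Step 2.** For each $z\in Z$ choose $z^+\gg z$ with $\mathsf d(z,z^+)<\delta$. The open sets $I^-(z^+)\cap B_\delta(z)$ cover $Z$. Take a finite subcover with centers $z_1,\dots,z_k$, numbered so that $u(z_1)\le\dots\le u(z_k)$. The function
$$z\mapsto\max_j\,\min\big(\tau(z,z_j^+),\ \delta-\mathsf d(z,z_j)\big)$$
is continuous and positive on $Z$, hence at least some $\varepsilon\in(0,\eta]$. Let $\sigma_j$ be a timelike geodesic of length at least $\theta$ from a point of $F$ to $z_j^+$.

Let $x\in E$, and take $z\in Z$ with $x\le z$ and $u(z)=u(x)$. Choose an index $j(x)$ attaining the above maximum at $z$. Then
$$\tau(x,z_{j(x)}^+)\ge\varepsilon,\qquad u(z_j)\le u(x)+\omega(\delta)\quad\text{for all }j\le j(x).\tag{3.3}$$
If $j\le j(x)$ and $x\ll\sigma_j(s)$, then
$$(1-s)\theta\le\tau(\sigma_j(s),z_j^+)\le\tau(x,z_j^+)\le\zeta .$$
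Together with (3.2), this shows that
$$j\le j(x),\quad x\ll\sigma_j(s)\qquad\Longrightarrow\qquad s>0,\quad \mathsf d(\sigma_j(s),z_j)\le\eta.\tag{3.4}$$

**Step 3.** Given $\varepsilon'$, take the list
$$\sigma_1(0),\ \sigma_1(\tfrac1q),\ \dots,\ \sigma_1(1),\ \sigma_2(0),\ \sigma_2(\tfrac1q),\ \dots,\ \sigma_k(1).$$
Here $q$ is so large that, for all $x\in E$, the values of $\tau(x,\cdot)$ at consecutive points of the same $\sigma_j$ differ by at most $\varepsilon'$.

Property (a) follows from (3.3). If $T_{i-1}(x)<\varepsilon$, then $y_i$ belongs to a curve $\sigma_j$ with $j\le j(x)$. If also $T_{i-1}(x)<T_i(x)$, then $x\ll y_i$. By (3.4), $y_i$ is not the first point of $\sigma_j$, so $y_{i-1}$ is its predecessor on $\sigma_j$. This bounds the increment, and the rest of (b) holds with $z=z_j$. $\square$

# Part II. Disintegration Theory

## 4. Preliminaries

Let $\mathfrak m$ be a Radon measure of full support on $X$, and let $N\in[2,\infty)$.

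### 4.1 The null energy condition

Following [21], $(X,\mathfrak m)$ satisfies $\mathsf{NEC}(N)$ if, for some $p\in(0,1)$ and every compact $Q$, the condition $\mathsf{wTCD}^e_p(K,N)$ of [10] holds on $J(Q)$ for some $K=K_Q$. We may take $K<0$.

We use only the resulting Brunn–Minkowski inequality [10, Proposition 3.4]. Let $A,B\subset Q$ be compact sets of positive measure with $\tau>0$ on $A\times B$, and put $k:=\sqrt{-K/N}\,\max_{A\times B}\tau$. Then
$$\mathfrak m(M_t(A,B))^{\frac1N}\ge\frac{\sinh((1-t)k)}{\sinh k}\,\mathfrak m(A)^{\frac1N}+\frac{\sinh(tk)}{\sinh k}\,\mathfrak m(B)^{\frac1N}.\tag{4.1}$$

**Lemma 4.1.** *Assume $\mathsf{NEC}(N)$. For every compact $P$, every $t\in(0,1)$ and every $N'>N$, there is $\varepsilon_*>0$ such that*
$$\mathfrak m(M_t(A,y))\ge(1-t)^{N'}\mathfrak m(A)\tag{4.2}$$
*whenever $y\in P$, $A\subset P$ is compact, and $0<\tau(\cdot,y)\le\varepsilon_*$ on $A$. The same holds after reversing time.*

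*Proof.* We may assume $\mathfrak m(A)>0$. Let $Q$ be the closed $1$-neighborhood of $P$. Apply (4.1) with $B$ a small closed ball about $y$, and drop the last term. As the radius tends to zero, the compact sets $M_t(A,B)$ decrease to $M_t(A,y)$. It remains to note that $\sinh((1-t)k)/\sinh k\to1-t$ as $k\to0$. The reversed statement follows from the symmetry of (4.1). $\square$

The conclusion of Lemma 4.1 is the only curvature information used below.

### 4.2 The marriage theorem

We write $\mu k$ for the image of a measure $\mu$ under a Markov kernel $k$, and $\|\cdot\|$ for total variation.

**Theorem 4.2** (Strassen [24, Theorem 11]). *Let $\mu,\nu$ be finite Borel measures on compact metric spaces $F,F'$, and let $R\subset F\times F'$ be closed. Suppose that $\mu(A)\le\nu(R(A))$ for every compact $A\subset F$. Then there is a Markov kernel $k$ such that $\mu k\le\nu$ and $k(x,R(x))=1$ for $\mu$-a.e. $x$.*

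The usual statement has equal masses. To reduce to it, add to $F$ a point that is related to all of $F'$ and carries the missing mass.

## 5. Null Needle Decomposition

**Theorem 5.1.** *Let $X$ be an affinely regular spacetime such that $(X,\mathfrak m)$ satisfies $\mathsf{NEC}(N)$. Let $(C,u)$ be a compact shell, let $Z\subset C$ be compact and non-empty, and let $E$ be as in (3.1). Then there is a finite Borel measure $\beta$ on the set of generators ending in $Z$ such that*
$$\mathfrak m\llcorner_E=\int\gamma_\sharp\big((1-s)^{N-2}\,ds\llcorner_{[0,1]}\big)\,\beta(d\gamma).\tag{5.1}$$

Every needle has the density of a light cone in $N$-dimensional Minkowski space. Different needles may overlap.

*Proof.* **Step 1 – Parameters.** Let $P$ be given by Proposition 3.2. For $\eta\ge0$, let $\Gamma_\eta$ be the set of $\gamma\in\mathrm{Geo}$ with $\gamma_0\in E$ and $\gamma_1\in P$ for which some $z\in Z$ satisfies
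$$\mathsf d(\gamma_1,z)\le\eta,\qquad u(z)\le u(\gamma_0)+\eta.$$
Let $E_\eta$ be the union of their images. These sets are compact. As $\eta\downarrow0$, the sets $\Gamma_\eta$ decrease to $\Gamma_0$, which is the set of generators ending in $Z$. Hence $E_\eta$ decreases to $E$.

Fix $t\in(0,1/2)$ and put
$$N':=N+t,\qquad c:=(1-t)^{N'-1},\qquad D:=t^{-2}.$$
Choose $\eta\in(0,t]$ with $\mathfrak m(E_\eta\setminus E)\le t^2$ and $\eta\le\varepsilon_*$, where $\varepsilon_*$ comes from Lemma 4.1 for $(P,t,N')$. Take $\varepsilon$ from Proposition 3.2, and the list $y_1,\dots,y_n$ corresponding to $\varepsilon':=e^{-D}\varepsilon/2$. Constants implicit in $O(\cdot)$ below depend only on $N$ and $\mathfrak m(E)$.

**Step 2 – Partition of unity.** Define
$$w_i(x):=\log\frac{T_i(x)}{T_{i-1}(x)}\qquad\text{if }x\in E\text{ and }e^{-D}\varepsilon\le T_{i-1}(x)<T_i(x)\le\varepsilon,$$
and $w_i(x):=0$ otherwise. Let $x\in E$. By Proposition 3.2, the first of the values $T_i(x)$ in $[e^{-D}\varepsilon,\varepsilon]$ is at most $\frac32e^{-D}\varepsilon$, and the last is at least $\varepsilon/2$. Therefore
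$$0\le w_i\le\log\tfrac32,\qquad D-2\le\sum_iw_i\le D\quad\text{on }E.\tag{5.2}$$

For $z\in E_\eta$, let $\bar w_i(z)$ be the length of
$$[\log T_{i-1}(z),\log T_i(z)]\cap[\log\varepsilon-D-2,\ \log\varepsilon],$$
with $\log0=-\infty$. Put $\bar w_i:=0$ off $E_\eta$. Then $\bar w_i\ge w_i$ and $\sum_i\bar w_i\le D+2$. We claim that
$$w_i(x)>0,\quad z\in M_t(x,y_i)\qquad\Longrightarrow\qquad\bar w_i(z)\ge\frac{w_i(x)}{1-t}.\tag{5.3}$$

Indeed, by Proposition 3.2(b), all timelike geodesics from $x$ to $y_i$ belong to $\Gamma_\eta$, so $z\in E_\eta$. By Proposition 3.1, the interval $[\log T_{i-1}(z),\log T_i(z)]$ contains the interval of length $w_i(x)/(1-t)$ with right end point $\log((1-t)T_i(x))$. The latter lies in $[\log\varepsilon-D-2,\log\varepsilon]$, because $\log2+2\log\frac32<2$. This proves (5.3).

Set $\mu_i:=D^{-1}w_i\,\mathfrak m$ and $\bar\mu_i:=D^{-1}\bar w_i\,\mathfrak m$, so that $\bar\mu_i\ge\mu_i$. By (5.2) and the choice of $D$ and $\eta$,
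$$\Big\|\mathfrak m\llcorner_E-\sum_i\mu_i\Big\|=O(t^2),\qquad\sum_i\|\bar\mu_i-\mu_i\|=O(t^2).\tag{5.4}$$

**Step 3 – Contraction.** The compact set
$$F_i:=\{x\in E:\ e^{-D}\varepsilon\le\tau(x,y_i)\le\varepsilon\}$$
contains $\{w_i>0\}$, and (4.2) holds for its compact subsets with $y=y_i$. Theorem 4.2 gives a Markov kernel $k_i$, with $k_i(x,\cdot)$ concentrated on $M_t(x,y_i)$, such that
$$(\mathfrak m\llcorner_{F_i})\,k_i\le(1-t)^{-N'}\mathfrak m.$$

Fix a Borel selection of a timelike geodesic for each chronological pair in $P$. It exists because the end-point map is continuous on a compact subset of $\mathrm{Geo}$ containing all these geodesics. Using it off $F_i$ and on the exceptional null set, we may assume that $k_i(x,\cdot)$ is defined and concentrated on $M_t(x,y_i)$ for every $x\in P\cap I^-(y_i)$.

For Borel $f\ge0$, (5.3) gives
$$\int_{F_i}w_i(x)\int f(z)\,k_i(x,dz)\,\mathfrak m(dx)\le(1-t)\int_{F_i}\int\bar w_i(z)f(z)\,k_i(x,dz)\,\mathfrak m(dx)\le(1-t)^{1-N'}\int\bar w_if\,d\mathfrak m.$$
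In other words,
$$c\,\mu_ik_i\le\bar\mu_i.\tag{5.5}$$

**Step 4 – Riesz decomposition.** Let $\mu_i-c\,\mu_ik_i=b_i-r_i$ be the decomposition into positive and negative parts. Then $b_i\le\mu_i$, and $r_i\le\bar\mu_i-\mu_i$ by (5.5). Hence (5.4) gives
$$\sum_i\|r_i\|=O(t^2),\qquad\sum_i\|b_i\|=(1-c)\sum_i\|\mu_i\|+\sum_i\|r_i\|=O(t).\tag{5.6}$$
Choose an integer $J$ with $(1-t)^J\le t$. Telescoping,
$$\mu_i=\sum_{j=0}^{J-1}c^j(b_i-r_i)k_i^j+c^J\mu_ik_i^J.$$
Since $c\le1-t$, we have $\sum_jc^j\le1/t$ and $c^J\le t$. Summing over $i$ yields
$$\Big\|\mathfrak m\llcorner_E-\sum_i\sum_{j=0}^{J-1}c^j\,b_ik_i^j\Big\|=O(t).\tag{5.7}$$

**Step 5 – From chains to geodesics.** Run the Markov chain $x_0,\dots,x_J$ with initial measure $b_i$ and kernel $k_i$. Put $s_j:=1-(1-t)^j$. Almost surely,
$$\tau(x_j,x_{j+1})=(s_{j+1}-s_j)\,\tau(x_0,y_i),\qquad\tau(x_J,y_i)=(1-s_J)\,\tau(x_0,y_i).$$
Thus $\tau$ is additive along $x_0,\dots,x_J,y_i$. Concatenating the selected geodesics gives a timelike geodesic $\gamma$ from $x_0$ to $y_i$ with $\gamma_{s_j}=x_j$. Since $b_i\le\mu_i$, we have $w_i(x_0)>0$ almost surely, so $\gamma\in\Gamma_\eta\subset\Gamma_t$.

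Let $\beta_t$ be $1/t$ times the sum over $i$ of the resulting measures on $\Gamma_t$. By (5.6), $\|\beta_t\|=O(1)$. Moreover,
$$t\,c^j=(1-s_j)^{N'-2}(s_{j+1}-s_j).$$
So (5.7) says that, for $f\in C_b(X)$,
$$\int_Ef\,d\mathfrak m=\int\sum_{j=0}^{J-1}f(\gamma_{s_j})(1-s_j)^{N'-2}(s_{j+1}-s_j)\,\beta_t(d\gamma)+O(t)\|f\|_\infty.\tag{5.8}$$

**Step 6 – The limit.** Let $t\to0$. The partition $s_0,\dots,s_J,1$ has mesh at most $t$, and $N'\to N$. The functions $f\circ\gamma$, $\gamma\in\Gamma_1$, are equicontinuous. Hence the sum in (5.8) converges to $\int_0^1f(\gamma_s)(1-s)^{N-2}ds$, uniformly on $\Gamma_1$.

As $\Gamma_1$ is compact, a subsequence of $\beta_t$ converges weakly to a finite measure $\beta$. It is concentrated on $\bigcap_{t>0}\Gamma_t=\Gamma_0$, and (5.8) becomes (5.1). $\square$

**Remark 5.2.** Reversing time and replacing $u$ by $-u$ gives the following statement. If $S\subset C$ is compact, then the restriction of $\mathfrak m$ to the set of end points of generators starting on $S$ is a superposition of measures $\gamma_\sharp(s^{N-2}ds)$ over such generators.

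# Part III. From Needles to Singularities

## 6. Focusing

Throughout this section the hypotheses of Theorem 5.1 on $(X,\mathfrak m)$ are in force, and $(W,u)$ is a shell with a collar $(U,\lambda)$. The next estimate takes the place of the Raychaudhuri equation.

**Theorem 6.1.** *Let $s\in(0,a)$, and let $Z\subset W\setminus U$ and $A\subset\{\lambda<a-s\}$ be compact and non-empty. Suppose that each point of $A$ is the initial point of a generator ending in $Z$. Let $\Lambda_*$ be the infimum of the affine lengths of generators from $A^s$ to $Z$. Then*
$$\mathfrak m(A^s)\ge\Big(1+\frac{s}{\Lambda_*}\Big)^{-(N-2)}\mathfrak m(A).$$

*Proof.* Note that $\Lambda_*\ge a-\max_{A^s}\lambda>0$. Apply Theorem 5.1 to $C:=J(U\cup Z)\subset W$, so that $A\subset E$.

Let $\gamma$ be a generator that ends in $Z$ and meets $A$, and put $I:=\gamma^{-1}(A)$. Apply Definition 2.3 from the first time at which $\gamma$ lies in $U$. It shows that $\gamma^{-1}(U)$ is an interval, on which $g:=\lambda\circ\gamma$ is concave and ends at its maximal value $a$. So $g$ is strictly increasing until it reaches $a$.

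For $t\in I$, let $t'$ be the unique time with $g(t')=g(t)+s$. Then $\gamma_{t'}\in A^s$. Since $g^{-1}$ is convex, the map $t\mapsto t'$ does not decrease distances.

The restriction of $\gamma$ to $[t',1]$ is a generator from $A^s$ to $Z$, of affine length $(1-t')g'(t'+)$. By concavity,
$$s\ge g'(t'+)(t'-t)\ge\Lambda_*\frac{t'-t}{1-t'},\qquad\text{that is,}\qquad\frac{1-t}{1-t'}\le1+\frac s{\Lambda_*}.$$
These two facts give
$$\int_{\gamma^{-1}(A^s)}(1-t')^{N-2}\,dt'\ge\Big(1+\frac s{\Lambda_*}\Big)^{-(N-2)}\int_I(1-t)^{N-2}\,dt.$$
Integrate against $\beta$ and use (5.1). $\square$

**Lemma 6.2.** *Let $\gamma^k$ be generators with $\gamma^k_0\in U$ and $\gamma_0^k\to x$, where $\lambda(x)<a$. Suppose that $\mathsf d(x,\gamma^k_1)\to\infty$ and $\Lambda(\gamma^k)\le L<\infty$. Then $W$ contains an incomplete null ray starting at $x$, of affine length at most $L$.*

*Proof.* Put $\sigma_k(\ell):=\gamma^k(\ell/\Lambda(\gamma^k))$. By concavity,
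$$\lambda(\sigma_k(\ell))\le\lambda(\gamma^k_0)+\ell\tag{6.1}$$
as long as $\sigma_k$ is in $U$. In particular, $\sigma_k$ stays in $U$ for $\ell\le a-\lambda(\gamma_0^k)$.

For each integer $R$ with $U\subset B_R(x)$, and for large $k$, let $\ell_k(R)$ be the first time at which $\mathsf d(x,\sigma_k)=R$. By affine regularity and a diagonal argument, we may assume that for every such $R$:

- $\ell_k(R)$ converges to some $\ell(R)\in[a-\lambda(x),L]$;
- the generators $t\mapsto\sigma_k(t\,\ell_k(R))$ converge uniformly.

The limits are generators, and they are compatible under restriction. They define a continuous curve $\sigma$ with $\mathsf d(x,\sigma(\ell(R)))=R$. Hence $\ell(R)$ increases strictly to some $L'\le L$, and $\sigma:[0,L')\to W$ is an incomplete null ray. Finally, (6.1) gives $(\lambda\circ\sigma)'(0+)\le1$. $\square$

## 7. Final Results

### 7.1 Proof of the Main Theorem 1.1

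Fix $o\in X$.

**(1).** Suppose that $W$ is not compact, so that it is unbounded. Let $\delta\in(0,a/2)$, and let $R$ be such that $U\subset B_R(o)$. Since $W$ is the closure of its interior, there is a compact set $Z\subset W\setminus B_R(o)$ with $\mathfrak m(Z)>0$. Put $C:=J(U\cup Z)$, define $E$ by (3.1), and let $V:=\{0<\lambda<\delta\}$.

We first show that $\mathfrak m(E\cap V)>0$. Every point of $C$ is the end point of a generator starting on $S=\{\lambda=0\}$. By Remark 5.2,
$$\mathfrak m\llcorner_C=\int\gamma_\sharp(s^{N-2}ds)\,\beta^-(d\gamma)$$
for some measure $\beta^-$ on such generators. Since $\mathfrak m(Z)>0$, those that meet $Z$ have positive $\beta^-$-measure. Each of them crosses the collar from $\lambda=0$ to $\lambda=a$ before it meets $Z$. It therefore spends an interval of time of positive length in $E\cap V$, and the claim follows.

Choose a compact $A\subset E\cap V$ with $\mathfrak m(A)>0$. Theorem 6.1 with $s=\delta$, together with (1.1), gives
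$$e^{\kappa\delta}\le\Big(1+\frac\delta{\Lambda_*}\Big)^{N-2}.$$
This forces $N>2$ and $\Lambda_*<(N-2)/\kappa$. Thus some generator of affine length less than $(N-2)/\kappa$ starts in $\{\lambda<2\delta\}$ and ends outside $B_R(o)$.

Now let $\delta\to0$ and $R\to\infty$. A subsequence of the initial points converges to a point of $S$, and Lemma 6.2 yields the required ray.

**(2).** We may assume $A\neq\emptyset$. For large $R$, the compact set $Z_R:=W\cap\{\mathsf d(o,\cdot)=R\}$ is disjoint from $U$, and each point of $A$ is joined to it by a generator. Let $\Lambda_*(R)$ be the corresponding infimum in Theorem 6.1.

If $\Lambda_*(R)$ stayed bounded along a sequence $R\to\infty$, Lemma 6.2 would produce an incomplete null ray starting on $A^s$. Hence $\Lambda_*(R)\to\infty$, and Theorem 6.1 gives $\mathfrak m(A^s)\ge\mathfrak m(A)$. $\square$

### 7.2 Trapped sets

Any compact set that moves to the future generates a shell. Let $\Sigma$ be a compact space, and let $\Psi:\Sigma\times[0,1]\to X$ be continuous with $\Psi(p,c)\ll\Psi(p,c')$ for $c<c'$. Put $S_c:=\Psi(\Sigma,c)$ and
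$$W:=J^+(S_0)\setminus I^+(S_1),\qquad u(x):=\max\{c:\ x\in J^+(S_c)\}.\tag{7.1}$$
The set $W$ is closed and causally convex. Inside $W$ we have $\{u\ge c\}=J^+(S_c)$ and $\{u>c\}=I^+(S_c)$. Hence $u$ is continuous and $(W,u)$ is a shell, whose fronts are the sets $J^+(S_c)\setminus I^+(S_c)$.

Each point of $\{u=c\}$ is reached by a generator from $S_c$. Moving slightly along timelike geodesics shows that the open set $I^+(S_0)\setminus J^+(S_1)$ is dense in $W$.

We call the family $(S_c)$ *$\kappa$-trapped* if this shell has a $\kappa$-trapped collar with $\{\lambda=0\}=W\cap\bigcup_cS_c$. The shell then issues from the collar.

**Corollary 7.1.** *Let $X$ be an affinely regular spacetime such that $(X,\mathfrak m)$ satisfies $\mathsf{NEC}(N)$, and let $(S_c)$ be $\kappa$-trapped. Suppose that there is a continuous function $\mathsf t:X\to\mathbb R$ such that, for all large $r$, the slice $\{\mathsf t=r\}$ is connected and non-compact, and meets $J^+(S_0)$ in a non-empty compact set. Then $X$ contains an incomplete null ray of affine length at most $(N-2)/\kappa$.*

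*Proof.* Suppose that $W$ is compact, and take a large $r>\max_W\mathsf t$. Then
$$\{\mathsf t=r\}\cap J^+(S_0)=\{\mathsf t=r\}\cap I^+(S_1).$$
This set is non-empty, compact and relatively open in the slice, which is impossible. So $W$ is not compact, and Main Theorem 1.1(1) applies. $\square$

**Remark 7.2 (The smooth case).** Let $X$ be a smooth globally hyperbolic $n$-manifold satisfying the null energy condition, so that $\mathsf{NEC}(n)$ holds by [21]. Let $S_0$ be a closed acausal spacelike submanifold of codimension two, with both null expansions less than $-\kappa$. Flow it for a short time along a timelike vector field to obtain $(S_c)$.

For small $a$, the normal null geodesics of the surfaces $S_c$, with affine parameter $\lambda\in[0,a]$, form a collar. On $\{\lambda>0\}$ the field $\partial_\lambda$ is a multiple of $\nabla u$, with a factor that is constant along generators. Its divergence is therefore the null expansion, and (1.1) holds. Taking for $\mathsf t$ a Cauchy time function, Corollary 7.1 becomes Penrose's theorem.

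**Remark 7.3 (Optimality).** In the half-space $\{t<0\}$ of $n$-dimensional Minkowski space, $n\ge3$, take
$$u=t+|x|,\qquad W=\{t\ge-\rho,\ 0\le u\le\delta\},\qquad\lambda=t+\rho.$$
For $a<\rho$, the set $W\cap\{\lambda\le a\}$ is a $\kappa$-trapped collar with $\kappa=(n-2)/(\rho+\delta)$. The rays in the fronts starting on $\{\lambda=0\}$ all have affine length $\rho$. Letting $\delta\to0$ shows that the constant $N-2$ cannot be lowered.

### 7.3 Concluding remarks

- Only Lemma 4.1 was used. The results therefore hold on any affinely regular spacetime satisfying the timelike measure contraction property $\mathsf{TMCP}^e(K,N)$ of [10] in both time directions, for any $K\in\mathbb R$. For locally Lipschitz metrics, Braun and Sálamo Candal [4] derive timelike measure contraction from distributional lower bounds on the timelike Ricci curvature.

- Affine regularity holds for globally hyperbolic, locally Lipschitz metrics, because their timelike maximizers solve the geodesic equation in Filippov's sense [18] and hence satisfy $|\ddot\gamma|\le C|\dot\gamma|^2$ in charts. It also holds for generalized cones over proper geodesic spaces, where the fiber speed of a geodesic is proportional to the inverse square of the warping function [1]. We do not know whether it follows from $\mathsf{NEC}(N)$.

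- Theorem 5.1 is a contraction statement for families of fronts. We do not claim the full entropy concavity $\mathsf{NC}^e(N)$ of [7] on individual fronts. It would be interesting to know whether $\mathsf{NEC}(N)$ implies it on almost every front.
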